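\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\numberwithin{equation}{section}

\title{Degrees of Symmetric Boolean Functions\\ Beyond the Square-Root Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Let $G(n,m)$ be the largest value of $n-\deg f$ among functions $f:\{0,\ldots,n\}\to\{0,\ldots,m\}$ whose interpolating polynomial has degree greater than $\log_2m$. We show that
\[
 G(n,m)\ll n^{1/3}(\log mn)^{2/3}.
\]
In particular, a nonconstant symmetric Boolean function of $n$ variables has degree at least $n-n^{1/3+o(1)}$. This improves the prime-gap bound of von zur Gathen and Roche and, for large $n$, solves the problem of Cohen, Shpilka, and Tal of reaching $n-\sqrt n$. We also show that $G(n,m)\asymp\log m$ when $\exp(n^{0.525})\le m\le2^{n/2}$.
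\end{abstract}\section{Introduction}

Identify a function $f$ on $\{0,\ldots,n\}$ with its interpolating polynomial of degree at most $n$. A symmetric Boolean function of $n$ variables is a map $f:\{0,\ldots,n\}\to\{0,1\}$ applied to the Hamming weight, and its degree as a real multilinear polynomial is $\deg f$. Von zur Gathen and Roche~\cite{GR} asked how small this degree can be, both for two values and for values in $\{0,\ldots,m\}$.

Polynomials of very low degree are easy to set aside. Suppose $f$ takes values in $\{0,\ldots,m\}$ and has degree $D\ge1$. Its $D$th difference with step $q=\lfloor n/D\rfloor$ is a nonzero multiple of $q^D$, so
\begin{equation}\label{eq:low}
 \lfloor n/D\rfloor^D\le2^Dm.
\end{equation}
Hence $D>\log_2m$ implies $D>n/4$. For $n\ge2$ and $1\le m<2^n$, define the \emph{gap}
\[
 G(n,m)=\max\bigl\{n-\deg f:\ f:\{0,\ldots,n\}\to\{0,\ldots,m\},\ \deg f>\log_2m\bigr\}.
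\]
When $m=1$, the maximum is over all nonconstant functions.

Von zur Gathen and Roche proved that $G(p-1,1)=0$ for every prime $p$, which bounds $G(n,1)$ by the distance from $n+1$ to the preceding prime. With the theorem of Baker, Harman, and Pintz~\cite{BHP}, this gives
\[
 G(n,1)\ll n^{0.525}.
\]
A preprint of Li~\cite{Li} lowers the prime-gap exponent to $0.52$, and the Riemann hypothesis would give $O(\sqrt n\log n)$. Cohen, Shpilka, and Tal~\cite{CST} proved $G(n,1)\le\sqrt n$ when $n+1$ is the square of a prime, and posed the problem of proving this bound in general. For larger ranges they obtained $G(n,m)=o(n)$ when $m\le n^{1.475-\varepsilon}$. Beyond that range they excluded intermediate degrees up to about $n/3$.

Our main results are as follows.

\begin{theorem}[Cube-root bound]\label{thm:cube}
Uniformly for $n\ge2$ and $1\le m<2^n$,
\[
 G(n,m)\ll n^{1/3}(\log mn)^{2/3}.
\]
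\end{theorem}

\begin{theorem}[Sharp bound for large ranges]\label{thm:large}
Uniformly for $n\ge2$ and $1\le m\le2^{n/2}$,
\[
 \tfrac14\log_2m-2\le G(n,m)\ll\log m+n^{0.525}.
\]
\end{theorem}

Theorem~\ref{thm:cube} solves the problem of Cohen, Shpilka, and Tal for all sufficiently large $n$, with a power saving, and uses no information about primes. It also extends $G(n,m)=o(n)$ to all $m=e^{o(n)}$. Theorem~\ref{thm:large} shows that this range is optimal, and determines the order of the gap once $\log m\ge n^{0.525}$.

There is a consequence at the other end of the Fourier spectrum.

\begin{corollary}\label{cor:fourier}
Every symmetric function $\{\pm1\}^n\to\{\pm1\}$ other than the constants, parity, and its negative has a nonzero Fourier coefficient at a level $k$ with $1\le k\ll n^{1/3}(\log n)^{2/3}$.
\end{corollary}

This level governs the exponent in the running time of the Fourier algorithm for learning symmetric juntas~\cite{MOS}. Kolountzakis, Lipton, Markakis, Mehta, and Vishnoi~\cite{KLMMV} bounded it by $O(n/\log n)$, and Shpilka and Tal~\cite{ST} by $O(n^{0.525})$.

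Our starting point is the rigidity argument in Korsky's work on hitting arithmetic progressions~\cite[Lemma~2.2]{Korsky}. There a bounded integer sequence is shown to have small degree by finding a difference operator that annihilates it: a high difference is divisible by a product of primes exceeding its size. This principle goes back to Hall~\cite{Hall} and Ruzsa~\cite{Ruzsa}. Ordinary differences are too large in our problem, so we choose an operator adapted to $f$ by the pigeonhole principle, in the spirit of Perelli and Zannier~\cite{PZ}. It has small coefficients and produces a sequence $h$ with prescribed runs of zeros. We then show that these runs cannot end.

For Theorem~\ref{thm:large}, the zeros are placed at the two ends of the interval. The outermost nonzero value of $h$ is then divisible by too many primes, just as in~\cite{Korsky}.

For Theorem~\ref{thm:cube}, the zeros are placed in the middle, and the decay of binomial coefficients takes the place of their divisibility. The innermost nonzero value of $h$ controls a family of weighted Fourier norms from both sides, so these norms vary slowly with the weight. A large gap makes the same norms vary quickly. The mechanism is related to Szeg\H{o}'s theorem on power series with finitely many distinct coefficients~\cite{Szego}.

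Our results do not decide whether the gap is bounded for a fixed range. Von zur Gathen and Roche found Boolean examples with gap $3$, and their conjecture is not resolved here.

\begin{conjecture}[von zur Gathen and Roche]
As $n\to\infty$, $G(n,1)=O(1)$.
\end{conjecture}

Section~\ref{sec:runs} constructs runs of zeros and estimates their effect. Section~\ref{sec:cube} proves Theorem~\ref{thm:cube} and its corollary, and Section~\ref{sec:large} proves Theorem~\ref{thm:large}. Logarithms without a subscript are natural.

\section{Runs of Zeros Control the Spectrum}\label{sec:runs}

Let $S$ be the shift $Sf(x)=f(x+1)$, and put
\[
 \Delta=S-1,\qquad U=\tfrac12(1+S),\qquad V=\tfrac12(1-S).
\]
For a function $f$ on $\{0,\ldots,n\}$, define
\[
 f_k=U^kV^{n-k}f(0)\qquad(0\le k\le n).
\]
For a function on $\{0,\ldots,N\}$ we use the same notation with $N$ in place of $n$.

We have $\deg f\le n-g$ if and only if $f_0=\cdots=f_{g-1}=0$. One direction is immediate. For the other, $V^jf(0)=(U+V)^{n-j}V^jf(0)$ is a combination of $f_0,\ldots,f_{n-j}$, so the Newton coefficients $\Delta^jf(0)$ with $j>n-g$ vanish. If $f$ is integer-valued of degree exactly $n-g$, then $\Delta^{n-g}f$ is a nonzero integer constant, and so
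\begin{equation}\label{eq:first}
 |f_g|\ge2^{-n}.
\end{equation}

The $f_k$ are Fourier coefficients. Let $\xi$ be uniform on $\{\pm1\}^n$, let $I$ count its entries equal to $-1$, and write $\xi_X=\prod_{i\in X}\xi_i$. Expanding $U^kV^{n-k}$ gives
\begin{equation}\label{eq:fourier}
 f_k=\E\bigl[(-1)^If(I)\xi_X\bigr]\qquad(|X|=k).
\end{equation}
If $|f|\le m$, Parseval's identity gives $\binom nkf_k^2\le m^2$. Therefore
\begin{equation}\label{eq:parseval}
 |f_k|\le m(k/n)^{k/2}\qquad(1\le k\le n).
\end{equation}

\begin{lemma}[Creating zeros]\label{lem:siegel}
Let $f:\{0,\ldots,n\}\to\{0,\ldots,m\}$, let $1\le s<n$, and put $N=n-s$. If $Z\subset\{0,\ldots,N\}$ has at most $(s+1)/2$ elements, there are integers $c_0,\ldots,c_s$ with $0<\sum|c_j|\le mn^2$ such that
\[
 h(x)=\sum_{j=0}^sc_jf(x+j)
\]
vanishes on $Z$. Moreover, $|h|\le(mn)^2$ on $\{0,\ldots,N\}$.
\end{lemma}

\begin{proof}
There are at least twice as many unknowns as equations, and the coefficients are integers bounded by $m$. Siegel's lemma gives a nonzero integer solution with $|c_j|\le(s+1)m$. Both bounds follow, since $s+1\le n$.
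\end{proof}

The next lemma shows that, when the zeros lie in the middle, the binomial weight of the innermost nonzero value determines the size of the first coefficients $h_k$. Its proof isolates that value by combining prescribed roots with a Chebyshev factor, a familiar device in approximation theory; compare~\cite{BEK,KLS}.

\begin{lemma}[The innermost value]\label{lem:inner}
Let $h:\{0,\ldots,N\}\to\Z$ be nonzero, with $|h|\le M$, and suppose that
\[
 t:=\min\{|N-2i|:h(i)\ne0\}\ge1.
\]
Put
\[
 W=2^{-N}\binom N{(N-t)/2},\qquad \ell=\lceil\log(4MN^2)\rceil,\qquad d=\lceil30N/t\rceil,\qquad r=2d\ell+1.
\]
If $0\le k\le N$ and $\lambda\ge\max\{t/N,\sqrt{k/N}\}$, then
\begin{equation}\label{eq:inner-upper}
 |h_k|\le(N+1)MW(e^3\lambda)^k.
\end{equation}
If $\rho>0$ and $A\ge\max\{r,N\rho^2,t^2/N\}$, then, with an absolute implied constant,
\begin{equation}\label{eq:inner-lower}
 W\le(2A/r)^{O(r)}\sum_{k\le\min\{r,N\}}|h_k|\rho^{-k}.
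\end{equation}
\end{lemma}

\begin{proof}
Work on $\{\pm1\}^N$, and write $Y=\sum\xi_i=N-2I$. The letter $y$ denotes a possible value of $Y$, and we set $z(y)=(y^2-t^2)/(4N)$. For $0\le y\le N-2$,
\[
 \frac{\Pr(Y=y+2)}{\Pr(Y=y)}=\frac{N-y}{N+y+2}\le e^{-(y+1)/N}.
\]
Multiplying these inequalities gives
\begin{equation}\label{eq:decay}
 \Pr(Y=y)\le We^{-z(y)}\qquad(|y|\ge t).
\end{equation}

\emph{The upper bound.} By~\eqref{eq:fourier}, for complex $w$ we have
\[
 H(w):=\sum_{k=0}^N\binom Nkh_kw^k=\E\Bigl[(-1)^Ih(I)\prod_{i=1}^N(1+w\xi_i)\Bigr].
\]
Pairing entries of opposite sign bounds the modulus of the product by $\exp(|Y||w|+N|w|^2/2)$. For $|y|\ge t$ we have $z(y)\ge(|y|-t)^2/(4N)$, and hence $|y||w|-z(y)\le t|w|+N|w|^2$. Thus~\eqref{eq:decay} gives
\[
 |H(w)|\le(N+1)MW\exp\bigl(t|w|+2N|w|^2\bigr).
\]
For $k=0$, take $w=0$. For $k\ge1$, apply Cauchy's estimate on $|w|=k/(N\lambda)$, where the exponent is at most $3k$, and use $\binom Nk\ge(N/k)^k$. This proves~\eqref{eq:inner-upper}.

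\emph{A polynomial that isolates one value.} Let $T_d$ be the Chebyshev polynomial of degree $d$. Put $z_j=z(t+2j)\ge jt/N$, and define
\[
 F(z)=\frac{2\ell}{dz}\Bigl(1-T_d\Bigl(1-\frac z{2d\ell}\Bigr)\Bigr),
 \qquad R(z)=F(z)^\ell\prod_{j=1}^\ell\Bigl(1-\frac z{z_j}\Bigr).
\]
Then $R$ is a polynomial of degree $d\ell$, and $R(0)=1$ because $T_d'(1)=d^2$. For $v\ge0$ we have $|T_d(1-v)|\le\max\{1,(2v)^d\}\le e^{2dv}$. Consequently $|F(z)|\le4\ell e^{z/\ell}/(dz)$ for $z>0$, and
\begin{equation}\label{eq:R}
 |R(z)|\le\frac{e^z}{\ell!}\Bigl(\frac{4\ell N}{dt}\Bigr)^\ell
 \le e^z\Bigl(\frac{4e}{30}\Bigr)^\ell\le e^{z-\ell}\qquad(z\ge z_\ell).
\end{equation}

Choose $y_0=\pm t$ with $h((N-y_0)/2)\ne0$, and let
\[
 Q(y)=(y+y_0)R(z(y)),
\]
a polynomial of degree $r$. We have $|Q(y_0)|\ge2$, while $Q$ vanishes at every other $y$ with $t\le|y|\le t+2\ell$. Since $h$ is integer-valued, \eqref{eq:decay} and~\eqref{eq:R} give
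\begin{equation}\label{eq:isolate}
 \bigl|\E[(-1)^Ih(I)Q(Y)]\bigr|\ge2W-2N^2MWe^{-\ell}\ge W.
\end{equation}

\emph{The norm of this polynomial.} If $|y|\ge t$, then $|Q(y)|\le2Ne^{y^2/(4N)}$. Hoeffding's inequality gives $\Pr(Y=y)\le e^{-y^2/(2N)}$, so these values contribute at most $4N^2(N+1)$ to $\E Q(Y)^2$.

If $|y|<t$, then $z=z(y)$ lies in $[-A,0)$. The bound $T_d'(x)\le d^2(2x)^{d-1}$ for $x\ge1$ gives $|F(z)|\le(6A/r)^d$. Also $1/z_j\le d/j$, so
\[
 \prod_{j=1}^\ell\Bigl|1-\frac z{z_j}\Bigr|\le\Bigl(\frac{2eAd}\ell\Bigr)^\ell\le\Bigl(\frac{6ed^2A}r\Bigr)^\ell.
\]
Both $d^{2\ell}$ and $N$ are at most $e^r$. It follows that $\E Q(Y)^2\le(2A/r)^{O(r)}$.

Finally, expand $Q(Y)=\sum_{|X|\le r}q_{|X|}\xi_X$. By~\eqref{eq:fourier}, the expectation in~\eqref{eq:isolate} equals $\sum_k\binom Nkq_kh_k$. For $k\le r$, Parseval's identity gives
\[
 \Bigl(\binom Nkq_k\rho^k\Bigr)^2\le\binom Nk\rho^{2k}\,\E Q(Y)^2
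 \le\frac{A^k}{k!}\,\E Q(Y)^2\le\Bigl(\frac{eA}r\Bigr)^r\E Q(Y)^2.
\]
Inserting this in~\eqref{eq:isolate} proves~\eqref{eq:inner-lower}.
\end{proof}

\section{The Cube-Root Bound}\label{sec:cube}

We compare a weighted norm of $h$ at two radii. The order $s$ of our difference operator may be much larger than the gap of $f$, in which case $h$ need not have any gap. We show that it nevertheless inherits the growth of the weighted norms of $f$.

For this we use Cartan's minimum modulus theorem in the following form; see~\cite[Lecture~11]{Levin}. Suppose $\Phi$ is holomorphic on $|w-w_0|\le2ea$, is bounded there by $K$, and has $\Phi(w_0)\ne0$. Then, for an absolute constant $C$,
\begin{equation}\label{eq:cartan}
 |\Phi(w)|\ge|\Phi(w_0)|\bigl(|\Phi(w_0)|/K\bigr)^C
\end{equation}
on $|w-w_0|\le a$, outside discs whose radii sum to at most $a/20$.

\begin{proof}[Proof of Theorem~\ref{thm:cube}]
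Suppose the theorem fails, and take a sequence of counterexamples for which the required constant tends to infinity. Each has degree $D>n/4$ by~\eqref{eq:low}. Put $g=\min\{n-D,\lfloor D/9\rfloor\}\gg n-D$, and restrict $f$ to $\{0,\ldots,D+g\}$. Renaming $D+g$ as $n$, we have
\[
 \deg f=n-g,\qquad g\le n/10,\qquad L:=\log(mn),\qquad \delta:=L\sqrt{n/g^3}\longrightarrow0.
\]
In particular $L\le\delta g$, so $g\to\infty$ and every fixed power of $mn$ is $e^{o(g)}$. Fix a sufficiently large absolute constant $B$. Implied constants may depend on $B$, and all inequalities are asserted far enough along the sequence.

\emph{Choosing the radius.} Let $J$ be the least positive integer $j$ such that
\[
 \sum_{k\le j}|f_k|\bigl(B\sqrt{j/n}\bigr)^{-k}\ge B^{-j/4}.
\]
The integer $j=\lfloor n/2\rfloor$ qualifies, since by~\eqref{eq:first} its sum is at least $2^{-n}B^{-n/10}$. The sum vanishes for $j<g$. Thus $g\le J\le n/2$. Set
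\[
 \rho=B\sqrt{J/n},\qquad \|f\|_\tau=\sum_{k\le J}|f_k|\tau^{-k}\quad(\tau>0).
\]
Then $\rho\le B$ and $L/\rho\le\delta g$. By minimality of $J$, the terms of $\|f\|_\rho$ with $k<J$ have sum at most $B^{-(J-1)/4}$. By~\eqref{eq:parseval}, the last term is at most $mB^{-J}$. Hence
\begin{equation}\label{eq:size}
 B^{-J/4}\le\|f\|_\rho\le B^{-J/5}.
\end{equation}

\emph{The difference operator.} Take
\[
 s=\lceil\sqrt\delta\,g/\rho\rceil,\qquad N=n-s.
\]
Since $L/(B\sqrt\delta)\le s\le\sqrt{\delta gn}+1$, we have $s\to\infty$ and $s=o(n)$. In particular $N\ge n/2\ge J$. We also have $s\rho=o(g)$. Apply Lemma~\ref{lem:siegel} to the set of $i$ with $|N-2i|<s/4$, which has at most $s/4+1$ elements. Regard the resulting $h$ as a function on $\{0,\ldots,N\}$, and put $\|h\|_\tau=\sum_{k\le J}|h_k|\tau^{-k}$.

Define
\[
 \Phi(w)=\sum_{j=0}^sc_j(w-1)^j(w+1)^{s-j}=\sum_{l=0}^s\gamma_lw^l.
\]
The identities $S=U-V$ and $1=U+V$ give $\sum c_jS^j=\sum\gamma_lU^lV^{s-l}$. Therefore
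\begin{equation}\label{eq:convolution}
 h_k=\sum_{l=0}^s\gamma_lf_{k+l},\qquad |\gamma_l|\le mn^2\,\frac{s^l}{l!}.
\end{equation}
In particular, $\sum|\gamma_l|(12\rho)^l\le mn^2e^{12s\rho}=e^{o(g)}$.

\emph{A circle on which the operator is not small.} We first find one suitable point, as in the subarc estimates of Borwein and Erd\'elyi~\cite{BE}. Let $P(\zeta)=\sum c_j\zeta^j$ and $q=\lceil2/\rho\rceil+1$. The lowest nonzero coefficient of $\prod_{\omega^q=1}P(\omega\zeta)$ has modulus at least $1$, so this product has modulus at least $1$ somewhere on the unit circle. By its rotational symmetry, we may take the point to be $\zeta_0=-e^{i\theta}$ with $|\theta|\le\pi/q$. Since $qL=o(g)$,
\[
 |P(\zeta_0)|\ge(mn^2)^{-q}=e^{-o(g)}.
\]
The point $w_0=(1+\zeta_0)/(1-\zeta_0)$ is purely imaginary, with $|w_0|\le\tan(\pi/(2q))\le\rho$. Thus
\[
 |\Phi(w_0)|=|1+w_0|^s|P(\zeta_0)|\ge e^{-o(g)}.
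\]
Now apply~\eqref{eq:cartan} with $a=2\rho$. The exceptional discs have total diameter at most $\rho/5$, so there is a radius $\sigma\in[\rho/4,\rho/2]$ with
\begin{equation}\label{eq:circle}
 \min_{|w|=\sigma}|\Phi(w)|\ge e^{-o(g)}.
\end{equation}

\emph{Discarding the high coefficients.} For $k\le J$, let $h_k'$ be the part of the sum in~\eqref{eq:convolution} with $k+l\le J$. We claim that
\begin{equation}\label{eq:truncate}
 \sum_{k\le J}|h_k-h_k'|\tau^{-k}\le B^{-J/2}\qquad(\rho/4\le\tau\le\rho).
\end{equation}
An omitted term has $j=k+l>J$ and contributes $(|\gamma_l|\tau^l)(|f_j|\tau^{-j})$. By~\eqref{eq:parseval}, its second factor is at most $m(4/B)^j(j/J)^{j/2}$. If $j\le2J$, the term is therefore at most $e^{o(g)}(6/B)^J$. If $j>2J$, then $l>j/2$, and $es\rho\le J/2$ gives
\[
 |\gamma_l|\tau^l\le mn^2(es\rho/l)^l\le mn^2(J/j)^{j/2}.
\]
The term is again at most $e^{o(g)}(6/B)^J$. There are at most $n^2$ terms, so~\eqref{eq:truncate} follows.

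\emph{The gap forces growth.} We have the identity
\begin{equation}\label{eq:laurent}
 \Phi(w)\sum_{k\le J}f_kw^{-k}=\sum_{k\le J}h_k'w^{-k}+\sum_{k\le J}\sum_{l>k}\gamma_lf_kw^{l-k}.
\end{equation}
By Cauchy's estimate and~\eqref{eq:circle}, the left side has modulus at least $e^{-o(g)}\|f\|_\sigma$ at some point of $|w|=\sigma$. Since $f_k=0$ for $k<g$, the last sum has modulus at most
\[
 \|f\|_\sigma\sum_{l>g}|\gamma_l|\sigma^l\le\|f\|_\sigma\,mn^2e^{-g}e^{es\rho}=e^{-g+o(g)}\|f\|_\sigma.
\]
The error in~\eqref{eq:truncate} is at most $e^{-g}\|f\|_\sigma$, by~\eqref{eq:size}. Using the gap once more, together with $\sigma\le\rho/2$, we obtain
\[
 \|h\|_\sigma\ge e^{-o(g)}\|f\|_\sigma\ge2^ge^{-o(g)}\|f\|_\rho.
\]
On the other hand, \eqref{eq:size}, \eqref{eq:convolution}, and~\eqref{eq:truncate} give $\|h\|_\rho\le e^{o(g)}\|f\|_\rho$. We conclude that
\begin{equation}\label{eq:growth}
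 \|h\|_\sigma\ge2^ge^{-o(g)}\|h\|_\rho,
\end{equation}
and also that
\begin{equation}\label{eq:hsize}
 \|h\|_\sigma\ge B^{-J/4},\qquad \|h\|_\rho\le e^{o(g)}B^{-J/5}.
\end{equation}

\emph{Locating the end of the run.} By~\eqref{eq:hsize}, $h$ is nonzero. Lemma~\ref{lem:inner} applies with $M=(mn)^2$ and $t\ge s/4$. Take $W$ and $r$ from that lemma, and write $t=u\sqrt{NJ}$. The standard entropy bounds for binomial coefficients give
\begin{equation}\label{eq:entropy}
 \frac{e^{-u^2J}}{N+1}\le W\le e^{-u^2J/2}.
\end{equation}
We show that $1\le u\le B/120$.

Use~\eqref{eq:inner-upper} with $\lambda=\max\{u,1\}\sqrt{J/N}$. Since $N\ge n/2$ and $\sigma\ge\rho/4$, we have $e^3\lambda/\sigma\le120\max\{u,1\}/B$. Hence
\[
 \|h\|_\sigma\le e^{o(g)}W\max\{1,120u/B\}^J.
\]
If $u>B/120$, the right side is at most $e^{o(g)}(ue^{-u^2/2})^J<B^{-J}$ because $B$ is large. This contradicts~\eqref{eq:hsize}. Thus $u\le B/120$, and
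\begin{equation}\label{eq:upperW}
 \|h\|_\sigma\le e^{o(g)}W.
\end{equation}

Next, our choice of $s$ gives
\[
 r\ll\frac{LN}t\ll\frac{Ln}s\le\frac L\rho\cdot\frac{n\rho^2}{\sqrt\delta\,g}\le\sqrt\delta\,B^2J=o(J).
\]
We may therefore use~\eqref{eq:inner-lower} with $A=B^2J$ to obtain
\begin{equation}\label{eq:lowerW}
 W\le(2B^2J/r)^{O(r)}\|h\|_\rho.
\end{equation}
The first factor is $e^{o(J)}$, so~\eqref{eq:hsize} gives $W\le e^{o(J)}B^{-J/5}$. Comparing this with~\eqref{eq:entropy} shows that $u\ge1$.

\emph{The run prevents growth.} Now that $t\ge\sqrt{NJ}$, the estimate for $r$ improves. With $x=\delta\sqrt{g/J}\le\delta$, we have
\[
 r\ll L\sqrt{n/J}=xg,\qquad J\le g/x^2.
\]
The function $v\log(2B^2J/v)$ is increasing for $0<v\le J$, so
\[
 r\log(2B^2J/r)\ll gx\log(1/x)=o(g).
\]
Equations~\eqref{eq:upperW} and~\eqref{eq:lowerW} now give $0<\|h\|_\sigma\le e^{o(g)}\|h\|_\rho$. This contradicts~\eqref{eq:growth} and completes the proof.
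\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fourier}]
We may assume $n\ge4$. Let $F(i)$ be the value of the function on inputs with $i$ entries equal to $-1$, and put $\phi(i)=(-1)^iF(i)$. By~\eqref{eq:fourier}, the Fourier coefficients of the function at level $k$ equal $\phi_k$. The function $\psi=U\phi$ maps $\{0,\ldots,n-1\}$ to $\{-1,0,1\}$ and satisfies $\psi_k=\phi_{k+1}$.

If $\psi$ were identically $0$, then $F$ would be constant. If it were identically $1$ or $-1$, then $F$ would be parity or its negative. Its range also prevents $\psi$ from having degree $1$. Thus $k:=n-1-\deg\psi$ is at most $G(n-1,2)$, and $\phi_{k+1}=\psi_k\ne0$. Theorem~\ref{thm:cube} gives the result.
\end{proof}

\section{The Sharp Bound for Large Ranges}\label{sec:large}

We use the theorem of Baker, Harman, and Pintz~\cite{BHP} in its quantitative form: for all sufficiently large $x$, the interval $(x,x+x^{0.525}]$ contains $\gg x^{0.525}/\log x$ primes.

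\begin{proof}[Proof of Theorem~\ref{thm:large}]
For the upper bound, let $f$ have degree $D>\log_2m$, so that $D>n/4$. Put
\[
 s=\lfloor(n-D)/4\rfloor,\qquad N=n-s.
\]
We may assume that $n$ is large and $s\ge100n^{0.525}$. By Lemma~\ref{lem:siegel}, there is an $h=\sum c_jS^jf$ that vanishes at the integers in $[0,s/5]$ and $[N-s/5,N]$ and satisfies $|h|\le(mn)^2$ on $\{0,\ldots,N\}$.

Rewrite the operator as a polynomial in $\Delta$. If its lowest term has degree $j$, then $j\le s<D$, so $h$ is a nonzero polynomial of degree $D-j\le N-s$. In particular, $h$ does not vanish throughout $\{0,\ldots,N\}$. Taking the $N$th difference of $hQ$ gives
\begin{equation}\label{eq:relation}
 \sum_{i=0}^N(-1)^i\binom Nih(i)Q(i)=0\qquad(\deg Q<s).
\end{equation}

After reflecting $h$ about $N/2$ if necessary, there is an integer $b$ such that $h(b)\ne0$ and all nonzero terms in~\eqref{eq:relation} have $N-b\le i\le b$. The prescribed zeros give $N-b>s/5$. We also have $b\ge N/2+s/10$. Otherwise we could choose $Q$ to vanish exactly at the other integers in $[N-b,b]$, and~\eqref{eq:relation} would give $h(b)=0$.

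Let $p$ be a prime in $(b-s/10,b]$, so that $N/2<p\le N$. Then $p\mid\binom Ni$ for $N-p<i<p$, whereas $p\nmid\binom Nb$. Take $Q(x)=\prod(x-i)$, where $i$ runs over the integers other than $b$ in
\[
 [N-b,N-p]\cup[p,b].
\]
Its degree is $2(b-p)+1<s$. Each factor of $Q(b)$ satisfies $0<b-i<b-s/5<p$, so $p\nmid Q(b)$. Reducing~\eqref{eq:relation} modulo $p$ leaves only the term $i=b$, and shows that $p\mid h(b)$. Hence
\[
 s\ll\sum_{b-s/10<p\le b}\log p\le\log|h(b)|\le2\log(mn),
\]
which proves the upper bound.

The lower bound is a pigeonhole version of the lattice construction in~\cite{CST}. It is trivial for $m=1$, so let $m\ge2$ and put $g=\lfloor\frac14\log_2(m/2)\rfloor$. Consider the functions $\{0,\ldots,n\}\to\{0,\ldots,\lfloor m/2\rfloor\}$ that vanish at every $i\le n/2$. There are more than $(m/2)^{n/2}\ge4^{ng}$ of them. Each of their Newton coefficients takes at most $2^nm+1\le4^n$ values, so two of the functions have the same last $g$ coefficients.

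Their difference has degree at most $n-g$. It is nonzero and has more than $n/2$ roots, so its degree exceeds $n/2\ge\log_2m$. Adding $\lfloor m/2\rfloor$ puts its values in $\{0,\ldots,m\}$. Thus $G(n,m)\ge g\ge\frac14\log_2m-2$.
\end{proof}

\end{document}
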